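\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}
\usepackage[parfill]{parskip}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}

\title{Tight Bounds for the Ordered Size Ramsey Number of Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P_n$ be the monotone path with $n$ edges. The \emph{ordered size Ramsey number} $\tilde r(P_r,P_s)$ is the least number of edges in a vertex-ordered graph that has a red $P_r$ or a blue $P_s$ however its edges are colored red and blue. Balogh, Clemen, Heath, and Lavrov placed it between $\frac18r^2s$ and $O(r^2s(\log s)^3)$ for $2\le r\le s$. We determine it up to an absolute constant factor in this whole range. In particular, $\tilde r(P_n,P_n)=\Theta(n^3\sqrt{\log n})$, while for fixed $r$ the order is $s\log s/\log^{(r)}s$, where $\log^{(r)}$ is the $r$-fold iterated logarithm. The proof also closes the gap in a 1975 theorem of Erd\H{o}s, Graham, and Szemer\'edi on long paths in sparse acyclic digraphs.
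\end{abstract}

\section{Introduction}

A basic question of Ramsey theory is how large a host graph must be if every coloring of its edges is to contain a monochromatic copy of a given graph. Measuring the host by its number of edges gives the \emph{size Ramsey number} of Erd\H{o}s, Faudree, Rousseau, and Schelp~\cite{EFRS}.

For paths, the order of this parameter is known in several settings. Beck~\cite{B} proved that it is linear for an undirected path and two colors. With $k$ colors, Beke, Li, and Sahasrabudhe~\cite{BLiS} showed that a sufficiently long path on $n$ vertices has size Ramsey number $\Theta(nk^2\log k)$. For a directed path in an oriented host, the two-color answer is $\Theta(n^2\log n)$, by results of Buci\'c, Letzter, and Sudakov~\cite{BLS} and of Letzter and Sudakov~\cite{LS}.

This paper concerns \emph{ordered graphs}, that is, graphs with a linearly ordered vertex set. All our paths are monotone increasing, and $P_n$ is the path with $n$ edges. Let $\tilde r(P_{n_1},\dots,P_{n_q})$ be the least number of edges in an ordered graph such that every $q$-coloring of its edges contains, for some $i$, a copy of $P_{n_i}$ in color $i$. The argument of Erd\H{o}s and Szekeres~\cite{ESz} shows that $K_{rs+1}$ is a host for $(P_r,P_s)$. Balogh, Clemen, Heath, and Lavrov~\cite{BCHL} found much sparser hosts and proved that
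\[
 \tfrac18r^2s\le\tilde r(P_r,P_s)\le Cr^2s(\log s)^3\qquad(2\le r\le s).
\]
They asked for the true order of growth. To our knowledge, neither bound has been improved since.

We answer this question for all $r$ and $s$. Put $\log^{(0)}s=s$ and $\log^{(i+1)}s=\max\{1,\log_2\log^{(i)}s\}$, and let $\log^*s$ be the least $i$ with $\log^{(i)}s=1$. For $r\ge2$, define
\[
 \phi(r,s)=\frac{\log_2\max\{2,\;r-\log^*s\}}{\log^{(r)}s}.
\]
This function is nonincreasing in $s$ and at most $\log_2r$. It is $\Theta(\log r)$ as soon as $r\ge2\log^*s$.

\begin{theorem}\label{thm:main}
For all $2\le r\le s$, with absolute implied constants,
\[
 \tilde r(P_r,P_s)=
 \begin{cases}
 \Theta\left((rs)^{3/2}\sqrt{\log r}\right)&\text{if }s\le r\log r,\\[6pt]
 \Theta\left(r^2s\,\phi(r,s)\log\dfrac{2s}{r\log r}\right)&\text{if }s\ge r\log r.
 \end{cases}
\]
\end{theorem}

For example, $\tilde r(P_n,P_n)=\Theta(n^3\sqrt{\log n})$. The order is $r^2s\log r\log s$ when $2\log^*s\le r\le\sqrt s$, and it is $s\log s/\log^{(r)}s$ when $r$ is fixed.

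Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two bounds of Theorem~\ref{thm:main} for $r\ge2\log^*s$. As in~\cite{BCHL}, the host is a random graph in which longer edges are less likely. We analyze all edge lengths together, by a weighted form of the Erd\H{o}s--Szekeres theorem. The lower bound combines depth reduction~\cite{EGS,V} with an exchange argument that gains a logarithm.

Section~\ref{sec:vertex} treats the vertex-coloring problem, which also gives the remaining range of Theorem~\ref{thm:main}. Let $g(k,s)$ be the least number of edges in an ordered graph such that every $k$-coloring of its vertices contains a monochromatic $P_s$. The bound obtained in~\cite{BCHL} is $g(k,s)\le se^{O(\log k\sqrt{\log s})}$.

\begin{theorem}\label{thm:vertex}
For all $k\ge2$ and $s\ge1$, with absolute implied constants,
\[
 g(k,s)=
 \begin{cases}
 \Theta(k^2s^2)&\text{if }s\le\log k,\\[4pt]
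 \Theta\left(k^2s\,\phi(k,s)\log\dfrac{2s}{\log k}\right)&\text{if }s\ge\log k.
 \end{cases}
\]
\end{theorem}

The case $k=2$ applies to an older problem. Let $f(n,n)$ be the least number of edges in an acyclic digraph that still has a directed path of length $n$ after any $n$ vertices are deleted. Erd\H{o}s, Graham, and Szemer\'edi~\cite{EGS} proved that $c_1n\log n/\log\log n<f(n,n)<c_2n\log n$; see Blocki and Cinkoske~\cite{BC} for more recent work on such digraphs. Giving the deleted vertices one color and all others a second color shows that $f(n,n)\le g(2,n)$. Hence
\[
 f(n,n)=\Theta\left(\frac{n\log n}{\log\log n}\right).
\]

Section~\ref{sec:multi} deals with the diagonal $q$-color number $\tilde r(P_n;q)=\tilde r(P_n,\dots,P_n)$. For fixed $q$, the bounds of~\cite{BCHL} are $\Omega(n^{2q-1})$ and $O(n^{2q-1}(\log n)^3)$.

\begin{theorem}\label{thm:multi}
For every fixed $q\ge2$, we have $\tilde r(P_n;q)=\Theta_q\left(n^{2q-1}(\log n)^{1/q}\right)$.
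\end{theorem}

Logarithms are to base $2$, except for $\ln$. We write $\log^+x=\max\{0,\log x\}$ and $[x]=\{1,\dots,\lfloor x\rfloor\}$. The \emph{depth} of an ordered graph is the largest number of vertices on a path. The depth of a vertex set is that of the subgraph it induces, and the depth of a vertex coloring is the largest depth of a color class. For a map $f$ from an ordered set to $\mathbb Z^q$, an \emph{inversion} is a pair $u<v$ with $f(u)\ge f(v)$ in every coordinate, and $\Inv(f)$ is the set of inversions. Finitely many values of the parameters can always be absorbed into the implied constants.

\section{Proof of the Upper Bound of Theorem~\ref{thm:main}}\label{sec:upper}

We work with $q$ colors, since this will be needed in Section~\ref{sec:multi}. The first lemma bounds the probability that a random graph has small depth. It avoids a union bound over labelings by comparing two edge densities, in the spirit of Clarkson and Shor~\cite{CS}.

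\begin{lemma}\label{lem:sampling}
Let the pairs of an ordered $N$-set $A$ have weights $w_{uv}\ge0$, and suppose that $w(\Inv(f))\ge Z$ for every $f\colon A\to[h]$. Let $G$ contain each pair $uv$ independently with probability at least $1-e^{-w_{uv}}$. Then $G$ has depth at most $h$ with probability at most $2^Ne^{-Z/2}$.
\end{lemma}

\begin{proof}
We may assume that the probabilities equal $1-e^{-w_{uv}}$. Let $f_G(v)$ be the largest number of vertices on a path ending at $v$. For $f\colon A\to[h]$, we have $f_G=f$ if and only if no inversion of $f$ is an edge and every $v$ with $f(v)>1$ has a neighbor $u<v$ with $f(u)=f(v)-1$. These conditions involve disjoint sets of pairs, so
\[
 \Pr[f_G=f]=e^{-w(\Inv(f))}\prod_{v:\,f(v)>1}(1-e^{-x_v}),\qquad\text{where}\quad x_v=\sum_{\substack{u<v\\f(u)=f(v)-1}}w_{uv}.
\]
Let $G'$ be the random graph defined by the weights $w_{uv}/2$. Since $1-e^{-x}\le2(1-e^{-x/2})$, we get $\Pr[f_G=f]\le2^Ne^{-Z/2}\Pr[f_{G'}=f]$. Now sum over $f$.
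\end{proof}

The next lemma is the weighted Erd\H{o}s--Szekeres theorem. Its proof was suggested by the covering arguments for conical densities in~\cite[Chapter~15]{M}.

Let $n_1\le\dots\le n_q$ be powers of two, and put $N=4\cdot8^qn_1\cdots n_q$. For $T\in\{1,2,4,\dots,2n_q\}$ and for $u<v$ in $[N]$, define
\[
 M(T)=\prod_{i:\,n_i\ge T}2T\prod_{i:\,n_i<T}8n_i,\qquad w_{uv}=\sum_{T:\;v-u\le4N/T}\frac{M(T)}N.
\]

\begin{lemma}\label{lem:weighted}
Every $f\colon[N]\to[n_1]\times\dots\times[n_q]$ satisfies $w(\Inv(f))\ge N/16$.
\end{lemma}

\begin{proof}
Put $z_i(v)=f_i(v)/n_i+v/N\in(0,2]$. Call $S\subseteq[N]$ a \emph{$T$-cluster} if
\begin{enumerate}[label=(\alph*),nosep]
\item $\max S-\min S\le4N/T$;
\item $z_i$ varies by at most $1/T$ on $S$ whenever $n_i\ge T$;
\item $f_i$ is constant on $S$ whenever $n_i<T$.
\end{enumerate}
By (b) and (c), any two elements of a $T$-cluster at distance at least $N/T$ form an inversion.

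Split $[N]$ into at most $2^q=M(1)$ sets that are $1$-clusters. We process each $T$-cluster $S$ as follows. If $|S|<N/(2M(T))$, discard it. Otherwise, if $T=2n_q$, then $|S|\ge2$ and $f$ is constant on $S$, and we \emph{mark} all of $S$. If instead $T\le n_q$, mark the elements at distance at least $N/T$ from a median of $S$. In both cases, each marked element forms inversions with at least $|S|/2\ge N/(4M(T))$ elements of $S$. By (a), these inversions have total weight at least $1/4$.

When $T\le n_q$, the unmarked elements of $S$ lie within distance $2N/T$ of each other. We split them into $2T$-clusters, which are processed in turn. For each $i$ with $n_i\ge2T$, cut the range of $z_i$ in half. For each $i$ with $n_i=T$, the function $f_i(v)/n_i=z_i(v)-v/N$ varies by at most $3/T$, so $f_i$ takes at most four values, and we split by its value. This produces at most $M(2T)/M(T)$ clusters.

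Give every $T$-cluster mass $1/M(T)$. The total mass starts at no more than $1$ and does not increase under splitting. Hence at most $N/2$ elements are discarded. All other elements are eventually marked, so $w(\Inv(f))\ge\frac12\cdot\frac N2\cdot\frac14$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $q\ge2$ and $2\le n_1\le\dots\le n_q$, and put $V=n_1\cdots n_q$ and $W=V/n_q$. Then
\[
 \tilde r(P_{n_1},\dots,P_{n_q})=O_q\Bigg(V\sum_{T=1,2,4,\dots}\frac1T\min\Big\{V,\ \log W\prod_{i=1}^q\min\{T,n_i\}\Big\}\Bigg).
\]
\end{lemma}

\begin{proof}
Rounding the $n_i$ up to powers of two changes the right side only by a factor $O_q(1)$, so we may use the notation above. Put $\Lambda=32\ln(8W)$, and let $G$ contain each pair $uv$ of $[N]$ independently with probability $1-e^{-\Lambda w_{uv}}$. Its expected number of edges is at most
\[
 \sum_{u<v}\min\{1,\Lambda w_{uv}\}\le\sum_T\frac{4N^2}T\min\Big\{1,\frac{\Lambda M(T)}N\Big\},
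\]
which is within the claimed bound.

For $f\colon[N]\to[n_1]\times\dots\times[n_{q-1}]$, let $G_f$ consist of the edges of $G$ that are inversions of $f$. Apply Lemma~\ref{lem:sampling} with weight $\Lambda w_{uv}$ on $\Inv(f)$ and weight zero elsewhere. By Lemma~\ref{lem:weighted}, we may take $h=n_q$ and $Z=\Lambda N/16$. Thus $G_f$ has depth at most $n_q$ with probability at most $(4W)^{-N}$. There are $W^N$ choices of $f$. So some $G$ has at most twice the expected number of edges and has a $P_{n_q}$ in every $G_f$.

Color the edges of this $G$ so that, for each $i<q$, there is no $P_{n_i}$ in color $i$. Let $f_i(v)\in[n_i]$ be the largest number of vertices on a path of color $i$ ending at $v$. Then $f_i$ increases along edges of color $i$, so all edges of $G_f$ have color $q$.
\end{proof}

For two colors, the term indexed by $T$ is at most $\min\{rs/T,\ T\log r,\ r\log r\}$. The first two bounds show that the sum is $O(\sqrt{rs\log r})$. If $s\ge r\log r$, then the terms with $T\le r$ or $T\ge s/\log r$ contribute $O(r\log r)$ in total, and every other term is at most $r\log r$. Therefore
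\begin{equation}\label{eq:upper}
 \tilde r(P_r,P_s)=
 \begin{cases}
 O\big((rs)^{3/2}\sqrt{\log r}\big)&\text{if }s\le r\log r,\\[2pt]
 O\big(r^2s\log r\,\log\frac{2s}{r\log r}\big)&\text{if }s\ge r\log r,
 \end{cases}
\end{equation}
for all $2\le r\le s$. For $r\ge2\log^*s$, this is the upper bound of Theorem~\ref{thm:main}.

\section{Proof of the Lower Bound of Theorem~\ref{thm:main}}\label{sec:lower}

We first reduce the problem to vertex coloring.

\begin{lemma}\label{lem:reduction}
Let $T\ge2$ be an integer with $a=\lfloor n_1/T\rfloor\cdots\lfloor n_{q-1}/T\rfloor\lfloor n_q/(qT)\rfloor\ge1$. Then
\[
 \tilde r(P_{n_1},\dots,P_{n_q})\ge T\,g(T^{q-1},a).
\]
\end{lemma}

\begin{proof}
Put $m=g(T^{q-1},a)$, and let $G$ have fewer than $Tm$ edges. Let $e(v)$ count the edges whose right end is at most $v$. For $j\in[T]$, the vertices with $(j-1)m\le e(v)<jm$ form an interval $I_j$ spanning fewer than $m$ edges. So $I_j$ has a coloring of depth at most $a$ with colors from $[T]^{q-1}$.

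Inside $[n_1]\times\dots\times[n_q]$, take a $T\times\dots\times T\times qT$ array of congruent boxes with $a$ points each. To a vertex $v\in I_j$ of color $c$, assign the box with index
\[
 \Big(c_1,\dots,c_{q-1},\ j+\sum_{i<q}(T-c_i)\Big).
\]
Let $f(v)$ be the $d(v)$th point of this box in lexicographic order, where $d(v)$ is the largest number of vertices on a monochromatic path in $I_j$ ending at $v$.

Suppose that an edge $u<v$ is an inversion of $f$. Then the box index of $u$ is at least that of $v$ in every coordinate. The coordinates of an index sum to $j+(q-1)T$, and $u$ lies in no later interval than $v$, so the indices are equal. Thus $u$ and $v$ have the same interval and the same color. This gives $d(u)<d(v)$, a contradiction. We may therefore color every edge by a coordinate in which $f$ increases, and then color $i$ contains no $P_{n_i}$.
\end{proof}

We use Valiant's depth-reduction lemma~\cite{V}, whose idea goes back to~\cite{EGS}. It allows parallel edges.

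\begin{lemma}\label{lem:valiant}
Let $a\ge2$ be real. An ordered graph with $n>a$ vertices and $m$ edges can be reduced to depth at most $a$ by deleting at most $m\log(4n/a)/\log a$ edges.
\end{lemma}

\begin{proof}
Number the vertices from $0$ with $\nu=\lceil\log n\rceil$ binary digits. Classify the edges by the most significant digit in which their ends differ, and delete the $\nu-\lfloor\log a\rfloor$ smallest classes. After the corresponding digits are erased, the numbers take at most $a$ values and still increase along every remaining edge.
\end{proof}

\begin{lemma}\label{lem:iterate}
Let $a\ge2$ and $y>0$ be real, and let $i\ge2$. If $G$ has at most $\frac{ya\log a}{2\log(4+4y)}$ edges, then $i-1$ disjoint sets of depth at most $a$ cover all but at most $ya\log^{(i)}a$ vertices of $G$.
\end{lemma}

\begin{proof}
Isolated vertices can be added to the first set, and there are at most $ya\log a$ others. Suppose that at most $ya\lambda$ vertices remain, where $\lambda\ge1$. Apply Lemma~\ref{lem:valiant} to them if there are more than $a$, and set aside one end of each deleted edge. The other vertices form a set of depth at most $a$. The number set aside is at most
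\[
 \frac{ya}{2\log(4+4y)}\big(\log(4+4y)+\log\lambda\big)\le ya\max\{1,\log\lambda\}.
\]
Perform this step $i-1$ times.
\end{proof}

The gain of a factor $\log k$ comes from the following exchange argument, which is related to one of Erd\H{o}s and Szemer\'edi~\cite{ESzem}.

\begin{lemma}\label{lem:swap}
Let $J,\kappa,b$ be positive integers with $4\mid J$, and let $0<t\le b/2$ satisfy $J^t\le\kappa/16$. Let $H$ be a $J$-partite graph with parts of size $\kappa b$ and average degree at most $t\kappa/4$. Then $H$ has an independent set of size $Jb/4$ with at most $2b$ vertices in each part.
\end{lemma}

\begin{proof}
Call a vertex \emph{light} if its degree is at most $t\kappa/2$. At least half of the vertices are light. For $i=1,\dots,J/4$, we find an independent set $S$ of $ib$ light vertices that meets at most $i$ parts, each in at most $2b$ vertices. For $i=1$, take $b$ light vertices in one part.

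Suppose that $S$ is given for some $i<J/4$. The parts that it misses contain at least $J\kappa b/4$ light vertices. At most $tJ\kappa b/8$ edges leave $S$, so at least $J\kappa b/8$ of these vertices have at most $t$ neighbors in $S$. A uniformly random $b$-subset $X\subseteq S$ contains any given set of $t'\le t$ elements of $S$ with probability at least $(b/(2|S|))^{t'}\ge J^{-t}$. Hence, for some $X$, some part missed by $S$ contains at least $\kappa bJ^{-t}/8\ge2b$ light vertices with no neighbor in $S\setminus X$. Replace $X$ by $2b$ of them.
\end{proof}

For later use, we allow the vertex set to be partitioned into intervals called \emph{atoms}. A \emph{cross edge} is an edge joining two different atoms. In this section all atoms are single vertices.

\begin{lemma}\label{lem:extract}
Let $k$ and $a$ be powers of two, with $k$ sufficiently large, and let $\sigma\ge1$. Put $b_0=\min\{a,\log k\}$ and $b_1=\max\{b_0,16(\sigma-1)\}$, and assume $b_1\le a$. Suppose that $G$ has at most $k^{5/2}a$ vertices, atoms of size at most $\sigma$, and at most $10^{-4}k^2ab_0\log(2a/b_1)$ cross edges. Then $G$ has a $68k$-coloring of depth at most $2a$.
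\end{lemma}

\begin{proof}
We remove one color class at a time. Suppose that at least $4ka$ vertices remain. Their number lies in $[Kka,4Kka)$ for a power of four $K$ with $4\le K\le k^{3/2}$. We will find a set of depth at most $2a$ with at least $K^{3/2}a/16$ vertices. This suffices: each value of $K$ occurs at most $64k/\sqrt K$ times, for a total of at most $64k$ classes, and the last vertices fit into $4k$ sets of size at most $a$.

Put $J=K^{3/2}$ and $\kappa=k/\sqrt K\ge k^{1/4}$, and consider the first $Kka=J\kappa a$ remaining vertices. For each $b\in\{a,a/J,a/J^2,\dots\}$ with $b\ge b_1$, cut them into $a/b$ consecutive \emph{blocks}, each made of $J$ consecutive \emph{parts} of size $\kappa b$. Let $E_b$ be the set of cross edges joining different parts of the same block. The sets $E_b$ are disjoint, and there are at least $\log(2a/b_1)/(2\log J)$ of them. Fix $b$ with $|E_b|\le2\cdot10^{-4}k^2ab_0\log J$.

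Put $t=b_0/(10\log J)$. Since $(\log J)^2\le11\sqrt K$, at least half of the blocks have average $E_b$-degree at most
\[
 8\cdot10^{-4}\,\frac{\kappa b_0\log J}{\sqrt K}\le\frac{t\kappa}4.
\]
Also $t\le b/2$ and $J^t\le k^{1/10}\le\kappa/16$. Applying Lemma~\ref{lem:swap} in these blocks gives a set $S$ of at least $Ja/8$ vertices that spans no edge of $E_b$ and has at most $2b$ vertices in each part.

In each part, remove from $S$ the vertices whose atom meets an earlier part. This costs at most $\sigma-1\le b/16$ vertices in each of the $Ja/b$ parts, so at least $Ja/16$ remain. Now a path in $S$ visits at most one part of each block, and so has at most $2b\cdot a/b=2a$ vertices.
\end{proof}

\begin{lemma}\label{lem:glower}
If $k\ge\max\{2,2\log^*s\}$ and $b=\min\{s,\log k\}$, then $g(k,s)=\Omega\big(k^2sb\log(2s/b)\big)$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large, as otherwise $s$ is bounded too. A graph with fewer than $\binom{k+1}2$ edges is properly $k$-colorable, so we may also assume $s\ge4$. Let $k'$ and $a$ be the largest powers of two not exceeding $k/200$ and $s/2$, and put $b_0=\min\{a,\log k'\}$.

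Let $G$ have at most $10^{-4}k'^2ab_0\log(2a/b_0)$ edges. By Lemma~\ref{lem:iterate} with $y=k'^{5/2}$ and $i=\log^*s$, fewer than $k/2$ sets of depth at most $a$ cover all but $k'^{5/2}a$ vertices. By Lemma~\ref{lem:extract} with $\sigma=1$, the rest can be covered by $68k'\le k/2$ sets of depth at most $2a\le s$.
\end{proof}

\begin{proof}[Proof of the Lower Bound of Theorem~\ref{thm:main} for $r\ge2\log^*s$]
We may assume that $r$ is large. If $s\le r\log r$, take $T=\lfloor\frac12\sqrt{rs/\log r}\rfloor$ in Lemma~\ref{lem:reduction}. Then $\sqrt r\le T\le r/2$ and $a=\Theta(\log r)$, so Lemma~\ref{lem:glower} gives
\[
 \tilde r(P_r,P_s)\ge T\,g(T,a)=\Omega\big(T^3(\log r)^2\big)=\Omega\big((rs)^{3/2}\sqrt{\log r}\big).
\]
If $s\ge r\log r$, take $T=r$. Then $a=\lfloor s/(2r)\rfloor\ge\frac14\log r$, and we obtain
\[
 \tilde r(P_r,P_s)\ge r\,g(r,a)=\Omega\Big(r^2s\log r\,\log\frac{2s}{r\log r}\Big).\qedhere
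\]
\end{proof}

\section{Proof of Theorem~\ref{thm:vertex}}\label{sec:vertex}

Suppose first that $k\ge2\log^*s$. The lower bound is Lemma~\ref{lem:glower}. For $s\le\log k$, the upper bound is given by $K_{ks+1}$. For $s\ge\log k$, it follows from~\eqref{eq:upper}, since $k\,g(k,s)\le\tilde r(P_k,P_{2ks})$ by Lemma~\ref{lem:reduction}.

From now on, $2\le k<2\log^*s$ and $s$ is large. Write
\[
 L=\log s,\qquad\lambda_i=\log^{(i)}s,\qquad\rho=\max\{2,k-\log^*s\},\qquad\phi=\frac{\log\rho}{\lambda_k}.
\]
We must show that $g(k,s)=\Theta(k^2\phi sL)$.

\subsection{The lower bound}

Lemma~\ref{lem:iterate} with $a=s$, $y=1/\lambda_k$, and $i=k$ leaves at most $s$ vertices for the last color. Hence $g(k,s)>sL/(6\lambda_k)$, which is enough when $k$ is bounded. For large $k$, we gain the factor $k^2$ by letting a color play different roles in different atoms.

\begin{lemma}\label{lem:palette}
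Let $G$ have $n$ vertices, atoms of size at most $\sigma$, and at most $m$ cross edges. Let $a\ge4\sigma$, and let $p$ be a positive integer. Then $G$ has a partial $p$-coloring of depth at most $a$ that uses at most one color in each atom and leaves at most
\[
 \frac mp\cdot\frac{\log^+(16n/(pa))}{\log(a/(2\sigma))}
\]
vertices uncolored. If $n\le pa/4$, then no vertex need be left uncolored.
\end{lemma}

\begin{proof}
Merge consecutive atoms into \emph{pieces} of size at most $2\sigma$, all but the last of size at least $\sigma$. Group the pieces into at most $\lceil n/(p\sigma)\rceil$ consecutive \emph{segments} of at most $p$ pieces. Independently in each segment, give the pieces distinct colors uniformly at random. We are done if there are at most $a/(2\sigma)$ segments, which holds when $n\le pa/4$.

Otherwise there are at most $2n/(p\sigma)$ segments. Contract them and apply Lemma~\ref{lem:valiant} with target depth $a/(2\sigma)$. Each deleted edge is monochromatic with probability $1/p$. Fix a coloring in which at most this fraction are monochromatic, and uncolor one end of each of those. A monochromatic path now meets at most $a/(2\sigma)$ segments, each in a single piece.
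\end{proof}

Fix a large constant $\rho_0$ and then a small constant $\eps>0$, and assume that $k$ is large. Put $a=s/15$, and let $G$ have at most $m=\eps k^2\phi a\log a$ edges. We will find a $k$-coloring of depth at most $s$. Set
\[
 h=\min\{k,\log^*s\},\qquad u=h-\lceil\log k\rceil\ge2,\qquad Z=k^3\lambda_u,\qquad Q=Z^6.
\]
Note that $\phi\lambda_h=\log\rho$ and $k^2\phi\log Q\le Z/100$.

\begin{claim}\label{cl:partition}
For some $\eta\in[\sqrt a,a]$, we can partition $V(G)$ into at most $Za/(Q\eta)$ intervals, called blocks, and refine this partition into at most $Za/\eta$ atoms, with the following properties. Call an edge \emph{local} if it joins different atoms of one block.
\begin{enumerate}[label=(\alph*),nosep]
\item There are at most $9\eps k^2\phi a\log Q$ local edges.
\item Each atom spans at most $m\eta/a$ edges.
\item For each atom, fewer than $\eta$ local edges have their right end in the atom but not at its last vertex.
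\end{enumerate}
\end{claim}

\begin{proof}
Let $I=\lfloor\log a/(2\log Q)\rfloor\ge\log a/(3\log Q)$ and $\eta_i=a/Q^i$. Starting from $\cP_0=\{V(G)\}$, we build interval partitions $\cP_1,\dots,\cP_I$. To obtain $\cP_i$, scan each $B\in\cP_{i-1}$ from left to right. Close the current interval as soon as it has received at least $\eta_i$ edges from earlier intervals of $B$. Also close it if adding the next vertex would make it span more than $m/Q^i$ edges.

Let $W_i$ count the edges that lie inside a member of $\cP_{i-1}$ but not inside a member of $\cP_i$, so that $\sum W_i\le m$. The first rule is used at most $W_i/\eta_i$ times. The second is used at most $Q^i$ times, since each interval it closes contains the left ends of more than $m/Q^i$ edges. Thus $N_i=\eta_i|\cP_i|$ satisfies
\[
 N_0=a,\qquad N_i\le N_{i-1}/Q+W_i+a.
\]
Summing gives $\sum_{i=0}^IN_i\le4Ia+2m$. So some $i\in[I]$ has both $W_i\le3m/I\le9\eps k^2\phi a\log Q$ and $N_{i-1}\le12a+6m/I\le Za$. Then $N_i\le Za$ as well. Take $\eta=\eta_i$, with $\cP_{i-1}$ as the blocks and $\cP_i$ as the atoms.
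\end{proof}

By (b), an atom spans at most $2k^2(\log k)\eta\log\eta$ edges. So Lemma~\ref{lem:iterate}, with $y=k^{5/2}$, covers all but $k^{5/2}\lambda_u\eta$ vertices of each atom by $u-1$ \emph{preliminary classes} of depth at most $\eta$. Let $R$ consist of the uncovered vertices and the right ends of all local edges, and delete $R$ from the preliminary classes. By (c), each atom has at most $\sigma=Z\eta$ vertices of $R$. In particular, $|R|\le Z^2a$.

For a block $B$ containing $m_B$ local edges, define
\[
 a_B=\frac{|R\cap B|}{Z^2}+\frac{m_B}{9\eps k^2\phi\log Q}+\frac{Q\eta}Z.
\]
Then $\sum_Ba_B\le3a$ and $a_B\ge16\sigma\sqrt Q$.

\begin{claim}\label{cl:block}
For every block $B$, the set $R\cap B$ has a $k$-coloring of depth at most $4a_B$ that uses at most $k-u+1$ colors in each atom.
\end{claim}

\begin{proof}
We color in rounds $j=u,\dots,h-1$. In round $j$, put $d=h-j$ and apply Lemma~\ref{lem:palette} to the uncolored vertices, with depth $a_B$ and $\lceil k/2^{d+2}\rceil$ new colors. These rounds use at most $k/2$ colors in total and at most $h-u$ in each atom.

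Let $x_uka_B=|R\cap B|$, and let $x_{j+1}ka_B$ vertices be uncolored after round $j$. Then $x_u\le Z^2$ and
\[
 x_{j+1}\le72\eps\phi\,2^d\log^+(2^{d+6}x_j).
\]
We show by induction that
\begin{equation}\label{eq:rounds}
 x_j\le\sqrt\eps\,4^{h-j}\phi(1+\phi)\lambda_j\qquad(u<j\le h).
\end{equation}
For $u\le j<h$ we have $\log^+(2^{d+6}x_j)=O(d+\phi+\lambda_{j+1})$. For $j=u$, this holds because $x_u\le k^6\lambda_u^2$ and $d\ge\log k$. For $j>u$, it follows from the induction hypothesis. Hence $x_{j+1}=O(\eps d2^d\phi(1+\phi)\lambda_{j+1})$ with an absolute constant, which gives the induction step when $\eps$ is small.

By~\eqref{eq:rounds}, the number $n$ of vertices still uncolored is at most $2\sqrt\eps(\log\rho)^2ka_B$. If $\rho\le\rho_0$, then $n\le\lfloor k/2\rfloor a_B/4$. In this case Lemma~\ref{lem:palette} finishes the coloring with $\lfloor k/2\rfloor$ new colors, one in each atom.

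Suppose that $\rho>\rho_0$, so that $\rho=k-h$ and $\phi=\log\rho$. Restrict to the uncolored vertices, and distribute the atoms among $t=\lceil k/\rho\rceil$ groups, working from left to right. Put each atom in a group that so far has at most $4n/t$ vertices, spans at most $16m_B/t^2$ cross edges, and contains the left ends of at most a $4/t$ fraction of the cross edges entering the atom. By the third condition, the groups together never span more than $4m_B/t$ cross edges. So each condition excludes at most $t/4$ groups, and a choice always exists.

At the end, each group has at most $4n/t+\sigma\le5\rho(\log\rho)^2a_B$ vertices. By Claim~\ref{cl:partition}(c), at most $\eta+n$ cross edges enter any atom, so each group spans at most
\[
 \frac{16m_B}{t^2}+\frac{4(\eta+n)}t\le\big(144\eps\rho^2\log\rho\,\log Q+8\rho(\log\rho)^2\big)a_B
\]
cross edges. Choose powers of two $k'\in(\rho/800,\rho/400]$ and $a'\in[a_B,2a_B)$. For these parameters, Lemma~\ref{lem:extract} has $b_0=\log k'$ and $b_1\le16\sigma\le a'/\sqrt Q$. As $\rho_0$ is large and $\eps$ is small, that lemma applies to every group. It colors the group with depth at most $4a_B$, using $68k'\le\rho/4$ new colors. This adds at most $t\rho/4\le k/2$ colors in total and at most $k-h$ in each atom.
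\end{proof}

Apply Claim~\ref{cl:block} in every block. In each atom, give the $u-1$ preliminary classes distinct colors that do not occur on $R$ in that atom.

Consider a monochromatic path inside a block $B$. It enters each atom after its first by a local edge, and hence at a vertex of $R$. All its vertices in such an atom therefore lie in $R$. So the path consists of at most $\eta$ vertices of one preliminary class, followed by a path in $R\cap B$. The whole coloring thus has depth at most $\sum_B(\eta+4a_B)\le15a=s$, as required.

\subsection{The upper bound}

We need a one-dimensional estimate that becomes stronger as the depth decreases. Its proof adapts the binary-search test for monotonicity~\cite{EKKRV} to random search trees~\cite{SA}. The use of good vertices follows~\cite{EGS}.

\begin{lemma}\label{lem:line}
Let $\delta,D,X>0$, and let $A\subseteq[n]$ satisfy $|A|\ge\delta n$. Let a graph on $A$ contain each pair $u<v$ independently with probability at least $1-e^{-D/(v-u)}$. Then it has depth at most $2^{-X-1}|A|$ with probability at most $2^{(1-\delta DX/64)|A|}$.
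\end{lemma}

\begin{proof}
Let $d(u,v)$ count the elements of $A$ between $u$ and $v$, inclusive. Call $v\in A$ \emph{good} if $d(u,v)\ge\delta|u-v|/4$ for all $u\in A$. The elements that fail for some $u>v$ can be covered greedily from the left by disjoint intervals in which $A$ has density less than $\delta/4$. So there are at most $\delta n/4$ of them. By symmetry, at least $|A|/2$ elements are good.

Fix $f\colon A\to[2^{-X-1}|A|]$, and let $c(v)$ be the sum of $1/|u-v|$ over the inversions $\{u,v\}$ containing $v$. Give the elements of $A$ independent uniform priorities in $[0,1]$. Call $u\ne v$ an \emph{ancestor} of $v$ if $u$ has the highest priority between $u$ and $v$, inclusive. Let $E_v$ be the event that no ancestor of $v$ forms an inversion with $v$.

If $E_u$ and $E_v$ both hold and $u<v$, then comparing both with the element of highest priority in $A\cap[u,v]$ gives $f(u)<f(v)$. Hence $\sum_v\Pr[E_v]\le2^{-X-1}|A|$.

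On either side of $v$, the ancestors are the records of a random sequence starting at $v$. They therefore occur independently, with probabilities $1/d(u,v)$. Given the priority of $v$, the conditions that $E_v$ imposes on the two sides are independent, and the probability of each is nondecreasing in that priority. So they are positively correlated. For good $v$, it follows that
\[
 \Pr[E_v]\ge\prod_{u:\,\{u,v\}\in\Inv(f)}\Big(1-\frac1{d(u,v)}\Big)\ge e^{-8c(v)/\delta},
\]
where we used $1-1/d\ge e^{-2/d}$ for $d\ge2$. By Jensen's inequality, the average of $c(v)$ over good $v$ is at least $\delta X\ln2/8$. With weights $D/(v-u)$, the inversions of $f$ thus weigh at least $\delta DX|A|\ln2/32$. Now apply Lemma~\ref{lem:sampling}.
\end{proof}

We now choose new parameters. Let $h$ be the largest integer with $h\le k$ and $\lambda_h\ge64$, so $h\ge2$. Put $\omega=\lambda_h$ and $j=k-h$. If $j>0$, then $\omega<2^{64}$ and $\log^*s\le h+5$. In all cases $\log(j+2)/\omega=O(\phi)$. Define
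\[
 u_0=1,\qquad u_1=\lfloor\omega/64\rfloor,\qquad u_{l+1}=2^{16^lu_l}\quad(1\le l<h).
\]
The numbers $\theta_l=\lambda_{h+1-l}$ satisfy $\theta_{l+1}=2^{\theta_l}$ and $\theta_l\ge64l$. By induction, $16^lu_l\le\theta_l/4$ and $u_{l+1}\le\theta_{l+1}^{1/4}$ for $1\le l<h$. In particular, $u_{h-1}\le\log L$ and $u_h\le L^{1/4}$. With $C$ and $C'$ large absolute constants, set
\begin{gather*}
 z=16k^3,\qquad\Gamma=\lceil L^{1/4}\rceil,\qquad K=z\Gamma,\qquad U_i=[zu_i]\subseteq[K],\qquad t=|U_{h-1}|,\\
 n=\Big\lceil\frac{C'ks}{z\omega}\Big\rceil,\qquad D_i=\frac{Ckz\log(j+2)}{2^i},\qquad\tau_l=\frac{|U_l|}{4l}.
\end{gather*}
The sequence $\tau_1,\dots,\tau_h$ is increasing. Since $k<2\log^*s$ and $s$ is large, we have $t\le\sqrt K$ and $\sqrt s\le n\le s^2$, and both $D_0$ and $k4^k$ are $o(\Gamma)$.

Fix a list of $K^8$ nonempty subsets of $[K]$, called \emph{ports}, each of size at most $20$, such that every $t$-subset of $[K]$ contains fewer than $t$ members of the list. Such a list exists: if each port consists of $20$ independent uniform samples, the failure probability is at most $K^tK^{8t}(t/K)^{20t}<1$.

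Our graph $G$ has vertex set $[n]\times[K]$, ordered lexicographically. We call $\{x\}\times[K]$ \emph{column $x$}. There are three kinds of edges, and all random choices are independent.
\begin{enumerate}[label=(E\arabic*)]
\item Join any two vertices whose columns are at distance at most $\Gamma$.
\item For $0\le i\le h-2$ and $y-x>\Gamma$, join each vertex of $\{x\}\times U_i$ to each vertex of $\{y\}\times U_i$ with probability $D_i/(|U_i|^2(y-x))$.
\item Let $H$ be a graph on $[n]$ containing each pair with $y-x>\Gamma$ with probability $2D_{h-1}/(y-x)$. At each $x$, assign different members of the list of ports to the incident edges of $H$. For each edge $xy$ of $H$, join its port in column $x$ completely to its port in column $y$.
\end{enumerate}
By Chernoff's bound, with probability $1-o(1)$ the maximum degree of $H$ is at most $L^2\le K^8$, so (E3) can be carried out; otherwise we omit these edges. The ports turn robustness under edge deletion into robustness under vertex deletion, an idea used with different gadgets in~\cite{BC}. The expected number of edges of $G$ is
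\[
 O(n\Gamma K^2+D_0n\log n)=O(D_0nL)=O(k^2\phi sL).
\]

Given a $k$-coloring of $V(G)$, call column $x$ \emph{concentrated} if some set of at most $2j$ colors covers more than half of $\{x\}\times U_0$. For $0\le i<l\le h$, say that column $x$ has \emph{type $(i,l,c)$} if color $c$ occurs at least $\tau_l$ times in it, and either
\begin{itemize}[nosep]
\item $i\le h-2$, and $c$ covers at least a $1/(4l^2)$ fraction of $\{x\}\times U_i$; or
\item $i=h-1$, and $c$ covers all but at most $t$ vertices of the column.
\end{itemize}

\begin{claim}\label{cl:types}
Every column is concentrated or has a type.
\end{claim}

\begin{proof}
Suppose that a column, which we identify with $[K]$, is a counterexample. Since $\sum_b1/(4b^2)<1/2$, any set of colors covering at least half of $U_i$ includes, for some $b\ge1$, $b$ colors that each cover at least a $1/(4b^2)$ fraction of $U_i$.

Apply this in $U_0$ to the colors other than the $2j$ most frequent ones, and put $l=j+b$. Together with those $2j$ colors, we get $l+j$ colors that each cover at least a $1/(4l^2)$ fraction of $U_0$. Here $l\le h$, because $l+j\le k$. As the column has no type, each of these colors occurs fewer than $\tau_l$ times in it.

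We may therefore take the largest $l$ with $j<l\le h$ for which some $l+j$ colors each occur fewer than $\tau_l$ times. These colors cover fewer than $2l\tau_l=|U_l|/2$ vertices. If $l=h$, they are all $k$ colors, which is impossible. If $l=h-1$, the remaining color $c$ occurs at least $K/2\ge\tau_h$ times and gives type $(h-1,h,c)$. If $l\le h-2$, then for some $b\ge1$ there are $b$ further colors that each cover at least a $1/(4b^2)$ fraction of $U_l$. Then $l+b\le h$. Since there is no type $(l,l+b,c)$, each of these colors occurs fewer than $\tau_{l+b}$ times. This contradicts the maximality of $l$.
\end{proof}

\begin{claim}\label{cl:typed}
With probability $1-o(1)$, every coloring in which at least $n/(4^lk)$ columns share some type $(i,l,c)$ has depth $\Omega(nz\omega/k)$.
\end{claim}

\begin{proof}
Fix $i$ and $l$, and put
\[
 \delta=\frac1{4^{l+1}k},\qquad N=\lceil\delta n\rceil,\qquad X=\frac{16^{l-1}u_{l-1}}2,\qquad Y=zu_{l-1}.
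\]
Split the columns of the given type into consecutive triples $x<x'<x''$. At most $n/\Gamma=o(\delta n)$ triples have $x''-x>\Gamma$, so we can choose $N$ triples with $x''-x\le\Gamma$. The number of possible choices is at most $\binom n{3N}\le\delta^{-3N}\le2^{YN}$.

Say that a triple $(x,x',x'')$ is \emph{linked} to a later triple $(y,y',y'')$ if some edge joins vertices of color $c$ in columns $x''$ and $y$. This is automatic when $y-x''\le\Gamma$. We show that, with high probability, the graph of links has depth greater than $2^{-X-1}N$ for every coloring. Identify each triple with its first column. We will use Lemma~\ref{lem:line} with $D=D_i/(16l^4)$. For large $C$,
\[
 \frac{\delta DX}{64}\ge\frac{C\,2^{l-17}}{l^4}\,Y\ge5Y,
\]
so the probability bound in that lemma is at most $2^{-4YN}$.

Suppose that $i\le h-2$. Fix the triples, and fix the subsets of $U_i$ that have color $c$ in their first and last columns. There are at most $2^{2YN}$ choices for these subsets. The edges of (E1) and the edges of (E2) with index $i$ between these subsets supply links independently, each with probability at least $1-e^{-D/(y-x)}$. By the union bound, the failure probability is at most $2^{-YN}$.

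Suppose that $i=h-1$, so that $t=Y$. An edge $x''y$ of $H$ supplies a link unless one of its ports avoids color $c$. By the choice of ports, there are at most $2tN$ such exceptions. Fix the triples, and consider the graph on them whose edges are given by the pairs with $y-x''\le\Gamma$ or $x''y\in E(H)$. Let $\mathcal B$ be the event that deleting some set of at most $2tN$ edges of $H$ reduces its depth to at most $2^{-X-1}N$. Now delete each edge of $H$ independently with probability $1/2$. Given $\mathcal B$, this achieves the same reduction with probability at least $2^{-2tN}$. Lemma~\ref{lem:line} applies to the thinned graph, so $\Pr[\mathcal B]\le2^{2tN}2^{-4YN}$. Summing over the choices of triples, the failure probability is again at most $2^{-YN}$.

Over all $i$ and $l$, these probabilities sum to $o(1)$. By (E1), a path of links gives a path of color $c$ through all vertices of that color in the middle columns of its triples. The number of vertices on this path is at least
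\[
 2^{-X-1}N\tau_l\ge\frac{nz}{32k}\cdot\frac{2^{-X}u_l}{l4^l}.
\]
If $l=1$, then $X=1/2$. If $l\ge2$, then $2^{-X}u_l=2^X\ge X\ge16^{l-1}u_1/2$. In both cases the last factor is $\Omega(u_1)=\Omega(\omega)$.
\end{proof}

\begin{claim}\label{cl:concentrated}
With probability $1-o(1)$, every coloring with at least $n/2$ concentrated columns has depth $\Omega(nz\omega/k)$.
\end{claim}

\begin{proof}
We may assume $j\ge1$, so that $\omega=O(1)$. Put $b=\lceil z/(8j)\rceil\ge2k^2$, and call a $b$-subset of some $\{x\}\times U_0$ a \emph{chunk}. In a concentrated column, disjoint monochromatic chunks cover at least $z/2-2j(b-1)\ge z/4$ vertices. So some color class contains a union $A$ of $M=\lceil nz/(8kb)\rceil$ disjoint chunks. Since $M\ge n/(8k)$, the number of possible sets $A$ is at most
\[
 \binom{n+M}M\binom zb^M\le\big(e(1+8k)\big)^M(8ej)^{bM}\le(16ej)^{|A|}.
\]
Identify $[n]\times U_0$ with $[nz]$. By (E1) and (E2), two vertices at distance $d$ in this set are adjacent with probability at least $\min\{1,D_0/(2zd)\}$. Apply Lemma~\ref{lem:line} with $\delta=1/(8k)$, $D=D_0/(2z)$, and $X=1$. A fixed $A$ has depth at most $|A|/4$ with probability at most $\big(2(j+2)^{-C/1024}\big)^{|A|}$. For large $C$, the union bound completes the proof, as $|A|\ge nz/(8k)$.
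\end{proof}

Fix a graph $G$ that has $O(k^2\phi sL)$ edges and satisfies the conclusions of Claims~\ref{cl:typed} and~\ref{cl:concentrated}. If a coloring fails the hypothesis of Claim~\ref{cl:typed}, then at most $n\sum_ll4^{-l}<n/2$ columns have a type. By Claim~\ref{cl:types}, it then satisfies the hypothesis of Claim~\ref{cl:concentrated}. So every $k$-coloring has depth $\Omega(nz\omega/k)$, which exceeds $s$ when $C'$ is large. This proves Theorem~\ref{thm:vertex}.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $r<2\log^*s$]
We may assume that $s$ is large. We have
\[
 r\,g\big(r,\lfloor s/(2r)\rfloor\big)\le\tilde r(P_r,P_s)\le g(r,s).
\]
The first inequality is Lemma~\ref{lem:reduction}. The second was observed in~\cite{BCHL}: if there is no red $P_r$, label each vertex by the length of the longest red path ending there, and note that edges between equal labels are blue. By Theorem~\ref{thm:vertex} and the monotonicity of $\phi$, the left side is $\Omega(r^2s\,\phi(r,s)\log s)$ and the right side is $O(r^2s\,\phi(r,s)\log s)$. In this range $\log\frac{2s}{r\log r}=\Theta(\log s)$, so the theorem follows.
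\end{proof}

\section{Proof of Theorem~\ref{thm:multi}}\label{sec:multi}

Fix $q$, let $n$ be large, and put $T_0=n/(\log n)^{1/q}$. For the upper bound, apply Lemma~\ref{lem:upper} with every $n_i$ equal to $n$. The term indexed by $T$ is at most $\min\{n^q/T,\ qT^{q-1}\log n\}$. Summing the second bound over $T\le T_0$ and the first over $T>T_0$ gives $O_q(n^q/T_0)$. Hence
\[
 \tilde r(P_n;q)=O_q(n^{2q}/T_0)=O_q\big(n^{2q-1}(\log n)^{1/q}\big).
\]

For the lower bound, take $T=\lfloor T_0/q\rfloor$ in Lemma~\ref{lem:reduction}. Both $a$ and $\log(T^{q-1})$ are then $\Theta_q(\log n)$. By Lemma~\ref{lem:glower},
\[
 \tilde r(P_n;q)\ge T\,g(T^{q-1},a)=\Omega_q\big(T^{2q-1}(\log n)^2\big)=\Omega_q\big(n^{2q-1}(\log n)^{1/q}\big),
\]
which completes the proof.

\end{document}
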